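# On the Existence of Space Filling Excitations of the Ground State of 3D Ising Spin Glasses with a Weak Power Law Tail

Claude

*Autonomous unpublished manuscript*

**Abstract.** We add to the 3D Gaussian Ising spin glass a sufficiently spread out power law tail of pair couplings, of arbitrarily small total variance. We prove that a bulk perturbation of order one then changes a finite fraction of the links of the ground state, with a probability that stays positive in the infinite volume limit. This is the behavior predicted by Replica Symmetry Breaking. The strictly nearest neighbor case is not decided.

---

Repelling a spin glass from its ground state (GS) with a bulk term of order one [1,2] separates the competing theories of the frozen phase. Replica Symmetry Breaking (RSB) [3] predicts the reversal of a macroscopic set of spins whose surface fills space. The droplet picture [4] predicts no macroscopic response. An intermediate picture [1,5] allows large excitations of finite energy, with a vanishing surface to volume ratio. From lattices of side up to 14, Marinari and Parisi [2] extrapolated this ratio to a nonzero value. Other data are compatible with a slow decay to zero [1,5,6], and the numerical debate continues [7].

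Much less has been proved. Franz and Parisi [8] computed the response by assuming RSB. Chatterjee [9] obtained macroscopic excitations whose energy is small compared with their surface, without bounding that energy. Newman and Stein [10] argue that space filling critical droplets are absent in the nearest neighbor model. RSB has been established at positive temperature for local overlaps, when the range [11] or the dimension [12] tends to infinity. We know of no published proof that the excitations of [2] exist in a fixed, translation invariant 3D Ising spin glass with summable variances.

Here we give such a proof, for power law models [13] arbitrarily close to the one simulated in [2].

We work on the torus $(\mathbb Z/L\mathbb Z)^3$, with $N=L^3$ spins and sup-norm distance $|\cdot|$. The Hamiltonian is $H(\sigma)=-\sum_{\{x,y\}}J_{xy}\sigma_x\sigma_y$. The couplings are independent centered Gaussians of variance

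$$v(x-y)=\mathbf 1_{\{x,y\text{ nearest neighbors}\}}+\frac{\delta\,R^{\alpha-3}}{(R+|x-y|)^{\alpha}},\qquad 3<\alpha<6 .$$

The tail adds a variance per site of at most $C_\alpha\delta$, for every $R\ge1$. The model of [2] is $\delta=0$.

Let $q(\tau)$ be the average of $\tau_x$ over the sites, and $q_l(\tau)$ the average of $\tau_x\tau_y$ over the $3N$ nearest neighbor links. Put $u=1-q_l$. The site and link overlaps of $\sigma,\sigma'$ are $q(\sigma\sigma')$ and $q_l(\sigma\sigma')$. We write $\sigma_0$ for a GS and call $H(\sigma)-H(\sigma_0)$ the *cost* of $\sigma$. The perturbed GS $\sigma_\epsilon$ minimizes $H(\sigma)+\epsilon\,q_l(\sigma_0\sigma)$, so its cost is at most $2\epsilon$.

**Theorem.** *Let $3<\alpha<6$ and $0<\delta\le1$. There is $R_0(\alpha,\delta)$ such that the following hold for each fixed $R\ge R_0$.*

*(i) There is $c>0$ such that, for all large $L$ and all $\epsilon>0$,*
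$$\mathbb P\big(1-q_l(\sigma_0\sigma_\epsilon)\ge c\big)\ \ge\ 1-e^{-c\epsilon}.$$

*(ii) For all $E,\eta>0$ there is $c'>0$ such that, for all large $L$, with probability at least $1-\eta$ every $\sigma$ of cost at most $E$ with $q(\sigma_0\sigma)^2\le1-\eta$ has $1-q_l(\sigma_0\sigma)\ge c'$.*

Since $u\le2(1-|q|)$, the excitations in (i) have macroscopic volume as well as macroscopic surface. Thus (i) excludes the droplet picture in these models, and (ii) excludes large excitations of the intermediate kind.

The proof follows the density of excitations at zero cost. We first show that their local overlap is nearly the same at all scales from $R$ to $L$. We then show that some of them have a local overlap bounded away from $\pm1$. Constants $c,C$ may change from line to line.

We start by defining this density. A *kernel* is a function $K(\tau)=\sum_S K_S\prod_{x\in S}\tau_x$ with all $K_S\ge0$. Products of kernels are kernels. We write $K\succeq K'$ if $K-K'$ is a kernel. We call $K$ *regular* if all $K_S>0$, and *normalized* if $K(\mathbf 1)=1$. For normalized $K$, the number $K(\sigma\sigma')$ is a scalar product of unit vectors, and $1-K(\sigma\sigma')$ is a weighted Hamming distance.

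Each kernel $\Sigma$ defines a centered Gaussian field $X$ with covariance $\Sigma(\sigma\sigma')$. Its law is invariant under the gauge transformations $X\mapsto X(\sigma\,\cdot)$. The field $-H$ corresponds to $\Sigma_0=\sum_{\{x,y\}} v(x-y)\tau_x\tau_y$. The constant term of $\Sigma$ shifts all energies equally, so we take it as large as needed. Set $\mathcal E(\Sigma)=\mathbb E\max X$.

For regular $\Sigma$ let $\sigma_0$ be the maximizer of $X$, and $\Delta(\tau)=X(\sigma_0)-X(\sigma_0\tau)$. Let $\rho(\tau)$ be the probability density of $\Delta(\tau)$ at $0^+$, and define the positive measure
$$\nu(g)=\sum_{\tau\ne\mathbf 1}\rho(\tau)g(\tau).$$
Viewing $\Sigma$ as a matrix, put $I(g)=g^T\Sigma^{-1}X$ and $\|g\|^2=g^T\Sigma^{-1}g=\sum_Sg_S^2/\Sigma_S$. If $K$ is normalized and $\Sigma\succeq VK$, then $\|K\|^2\le1/V$. We write $\mathbb E_1$ for the expectation given $\sigma_0=\mathbf 1$.

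**Lemma 1.** *Let $\Sigma$ be regular and $g(\mathbf 1)=0$.*

*(a) $\mathbb E_1e^{I(g)}\le e^{-\nu(g)+\|g\|^2/2}$.*

*(b) If $g\ge0$, then $e^{-\nu(g)-\|g\|^2/2}\le\mathbb P(\Delta\ge g\text{ everywhere})\le e^{-\nu(g)}$.*

*(c) $\mathcal E$ is concave on kernels. Its derivative at $\Sigma$ in any direction $K$ is $\frac12\nu(K(\mathbf 1)-K)$.*

The right side of (b) is the law of independent exponential gaps found in [8], which here becomes an inequality. Concavity in the bond variances, and the idea of conditioning on two replicas, come from [12].

*Proof.* Let $e^{\psi(t)}$ be $2^N$ times the probability that $X+tg$ is maximal at $\mathbf 1$. The Gaussian measure of a translated convex set is log-concave in the translation [14], so $\psi$ is concave. The Cameron–Martin formula gives
$$\psi(t)=\log\mathbb E_1e^{tI(g)}-t^2\|g\|^2/2,\qquad \psi(0)=0,\quad\psi'(0)=\mathbb E_1I(g).$$
For $g\ge0$ and $t\ge0$ we also have $e^{\psi(t)}=\mathbb P(\Delta\ge tg)=1-t\nu(g)+O(t^2)$. By linearity, $\psi'(0)=-\nu(g)$ for every $g$. Now $\psi(1)\le\psi'(0)$ gives (a) and the upper bound in (b). Jensen's inequality gives the lower bound.

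The same computation shows that the Hessian of $m\mapsto\mathbb E\max(X+m)$ at $0$ has off-diagonal entries $-2^{-N}\rho(\sigma\sigma')$. Its row sums vanish, so Gaussian interpolation gives the derivative in (c).

For concavity it suffices, by scaling and passing to zero temperature, to treat $\mathbb E\log Z$ with $Z=\sum_\sigma e^{X(\sigma)}$. Write $K_{ij}=K(\sigma^i\sigma^j)$ for Gibbs replicas. Integration by parts gives the second derivative
$$-\tfrac12\,\mathbb E\langle K_{12}^2-4K_{12}K_{13}+3K_{12}K_{34}\rangle. \tag{1}$$
Given $\sigma^1,\sigma^2$, the field has density $e^{-U}$, with $U''\ge2(\log Z)''$ as quadratic forms. Let $W=K(\sigma^1\cdot)-K(\sigma^2\cdot)$. The gauge transformation $\sigma^1\sigma^2$ shows that $\langle W\rangle$ has conditional mean zero. Its gradient is $(\log Z)''W$. The Brascamp–Lieb inequality $\mathrm{Var}f\le\mathbb E\,\nabla f^T(U'')^{-1}\nabla f$ [15] therefore gives
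$$\mathbb E\langle W\rangle^2\le\tfrac12\mathbb E\big(\langle W^2\rangle-\langle W\rangle^2\big).$$
Averaged over $\sigma^1,\sigma^2$, this says that (1) is nonpositive. ∎

By (c), $\mathcal E$ increases when a kernel is added. It also increases when a normalized kernel is replaced by a pointwise smaller normalized one. Since $\mathcal E(t\Sigma)=\sqrt t\,\mathcal E(\Sigma)$, we have the sum rule
$$\nu\big(\Sigma(\mathbf 1)-\Sigma\big)=\mathcal E(\Sigma). \tag{2}$$

We next show that low lying configurations can be duplicated. This is a quantitative, zero temperature counterpart of the key step in Panchenko's proof of ultrametricity [16].

Let $\xi(x)=1/(2-x)=\sum_{p\ge0}2^{-p-1}x^p$. Let $k_1,k_2,k_3$ be normalized kernels, $\bar k$ their mean, and $D=1-\bar k$. Assume that
$$\Sigma\text{ is regular},\qquad \Sigma\succeq V\xi(\bar k),\qquad\nu(D)=1. \tag{3}$$
Any convex combination $k$ of the $k_i$ satisfies $1-k\le3D$ and $3\bar k\succeq k$. Hence $\|k^p\|^2\le2\cdot6^p/V$. For small $\eta>0$ put $r=\lceil1/\eta\rceil$. We call a quantity *moderate* if it is at most $\exp(\eta^{-C})$, with $C$ absolute.

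**Lemma 2.** *For each moderate $E\ge1$ there are moderate $E',V'$ with the following property. Assume (3) with $V\ge V'$. Let $0\le n\le r+1$, and let $z$ satisfy $\nu(k\le z)\ge\eta^4$. Then, with probability at least $1-\eta^2$, for all $\sigma^1,\dots,\sigma^n,\sigma$ of cost at most $E$ with every $k(\sigma^l\sigma)\le z$, there are $\tau^1,\dots,\tau^r$ of cost at most $E'$ such that*
$$|k(\sigma^l\tau^i)-k(\sigma^l\sigma)|\le5\eta,\qquad k(\tau^i\tau^j)\le z+6\eta\quad(i\ne j).$$

*Proof.* If $z+6\eta\ge1$, take all $\tau^i=\sigma$. Otherwise we show that a sample without duplicates can be shifted to a far more probable one, by a map of limited multiplicity.

*Stable configurations.* Call $\sigma$ *$t$-stable* if $X(\sigma')\le X(\sigma)+tD(\sigma\sigma')$ for all $\sigma'$. Let $N_t$ be the number of such $\sigma$. If $f$ is $t$-Lipschitz for the distance $D$, any maximizer of $X-f$ is $t$-stable. Gauge invariance and Cameron–Martin give
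$$\mathbb E\sum_{\sigma\ t\text{-stable}}F(X(\sigma\,\cdot))=\mathbb E_1[F(X+tD)\,w],\qquad w=e^{-tI(D)-t^2\|D\|^2/2}. \tag{4}$$
We may assume $\|D\|\le1$. By Lemma 1(a), $\mathbb EN_t\le e^t$ and $(\mathbb E_1w^m)^{1/m}\le e^{t+mt^2/2}$. Also $1\le N_t(X+tD)\le N_{2t}(X)$, and $N_{2t}$ is gauge invariant. So (4) and Hölder's inequality give
$$\mathbb EN_t^{p+1}\le e^{t+(p+1/2)t^2}\,\mathbb EN_{2t}^{p+1/2}.$$
By iteration,
$$\mathbb EN_t^n\le\exp(C^nt^2)\qquad(t\ge1). \tag{5}$$
From now on $t=3E/\eta$.

*The shift.* Let $T\ge10\eta^{-4}$ be moderate; we fix it below. Let $h$ be the probability density on $[-1,1]$ proportional to $(1-(x-z-5\eta)^2/4)^m$, with $m=\lceil8\eta^{-2}\log(T/\eta)\rceil$. Outside $(z+4\eta,z+6\eta)$ we have $h\le\eta^{-1}e^{-m\eta^2/8}\le1/T$. The polynomial $G(x)=\int_x^1(h-1/T)$ then has $G(1)=0$ and $|G|\le1$, and on $[-1,1]$:

- $G(x)\le0$ for $x\ge z+6\eta$;
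- $G(x)-G(x')\le|x-x'|/T$ whenever $x'\le z+4\eta$;
- $G(x)\ge(1-2/T)\mathbf 1_{x\le z}-(1-x)/T$.

Put $g=G(k)$ and $g_\sigma=g(\sigma\,\cdot)$. The last property gives $\nu(g)\ge\eta^4/2$. Expanding $G$ in monomials gives $\|g\|\le C^m/(\eta\sqrt V)$, and $C^m$ is moderate.

If $t\|g\|\le\eta^4/8$, then (4), Cauchy–Schwarz and the Gaussian tail bound from Lemma 1(a) yield
$$\mathbb P\big(I(g_\sigma)>-\eta^4/4\text{ for some $t$-stable }\sigma\big)\le\exp\Big(t+t^2-\frac{\eta^8}{256\|g\|^2}\Big). \tag{6}$$
Given $T$, a moderate $V'$ ensures this condition, makes (6) at most $\eta^2/2$, and gives $T\|g\|\le1$.

*Encoding a failure.* Set $E'=E+4T$, and suppose that the conclusion fails for $\sigma^1,\dots,\sigma^n,\sigma$. Let $\hat\sigma^l$ maximize $X-tD(\sigma^l\cdot)$. It is $t$-stable, and $1-k(\sigma^l\hat\sigma^l)\le3E/t=\eta$. Choose $a_l\in\eta\mathbb Z\cap[-1,1]$ within $\eta$ of $k(\hat\sigma^l\sigma)$, and define
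$$\pi(\tau)=\big(\max_l|k(\hat\sigma^l\tau)-a_l|-\eta\big)_+ ,$$
with $\pi=0$ if $n=0$. Call $\tau$ a *candidate* if it has cost at most $E'$ and $\pi(\tau)\le\eta$. Candidates satisfy the first inequality of the lemma, and also $k(\hat\sigma^l\tau)\le z+4\eta$. Since the conclusion fails, there are no $r$ candidates with mutual overlaps at most $z+6\eta$.

Let $\sigma^*$ be the almost surely unique maximizer of $X-t\pi/3$. It is $t$-stable. Since $\pi(\sigma)=0$, it is a candidate of cost at most $E$. Outside the event in (6), $I(g_{\sigma^*})\le-\eta^4/4$.

For fixed data $(\hat\sigma,a,\sigma^*)$, let $\mathcal B$ be the set of fields with all these properties. By Cameron–Martin,
$$\mathbb P(X\in\mathcal B+Tg_{\sigma^*})\ge e^{T\eta^4/4-1}\,\mathbb P(X\in\mathcal B).$$

*Multiplicity.* Let $X'\in\mathcal B+Tg_{\sigma^*}$. By the second property of $G$, each $\hat\sigma^l$ is $(t+3)$-stable for $X'$. By the first, $\sigma^*$ strictly maximizes $X'-t\pi/3$ among the configurations whose overlap with it is at least $z+6\eta$.

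Hence, for given $(X',\hat\sigma,a)$, distinct possible values of $\sigma^*$ have overlap less than $z+6\eta$. A shift changes costs by at most $2T$, so all these values are candidates for each of the corresponding unshifted fields. There are therefore fewer than $r$ of them. Summing over the data,
$$\sum\mathbb P(X\in\mathcal B)\le e^{1-T\eta^4/4}\;r\,(3/\eta)^n\;\mathbb EN_{t+3}^n .$$
By (5), a moderate $T$ makes this at most $\eta^2/2$. ∎

We now show that two coupled regions have the same overlap. The geometric arguments are those of Talagrand's positivity principle [17] and of Panchenko's ultrametricity and synchronization theorems [16,18]. Concavity then removes the auxiliary term $\xi(\bar k)$. Below, $\omega(V)$ stands for $C(\log V)^{-c}$ with absolute constants.

**Lemma 3.** *Let $\Sigma$ be regular.*

*(a) For each $\theta>0$ there is $C_\theta$ such that $\Sigma\succeq s^2\xi(q)$ implies $\nu(q\le-\frac12)\le\theta\,\nu(1-q)+C_\theta/s$.*

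*(b) Let $a,b$ be normalized kernels, exchanged by a permutation of the sites that preserves $\Sigma$. If $\Sigma\succeq Vab$ and $V$ exceeds an absolute constant, then*
$$\nu\big((a-b)^2\big)\le\omega(V)\,\big(1+\nu(1-a^2)\big).$$

*Proof.* First assume (3), with $V$ above a suitable moderate threshold. If $\nu(k\le z)\ge\eta^4$, Lemma 2 with $n=0$ gives $r$ unit vectors with mutual products at most $z+6\eta$. Their sum has nonnegative square norm, so
$$z\ge-8\eta. \tag{7}$$
In general, multiplying $X$ by $\nu(D)$ achieves the normalization in (3) and replaces $V$ by $V\nu(D)^2$.

For (a), take all $k_i=q$ and a small $\eta$ with $\eta^4\le\theta$. If $s\nu(1-q)$ is large enough, (7) gives $\nu(q\le-\frac12)\le\eta^4\nu(1-q)$. Otherwise $\nu(1-q)\le C_\theta/s$. Either case proves (a).

For (b), take $(k_1,k_2,k_3)=(a^2,b^2,ab)$ and again assume (3) first. Divide $[-1,1]^3$ into cubes of side $\eta$. Call a cube *heavy* if the $\tau$ mapped into it have $\nu$-mass at least $\eta^4$. By (7), $k_3\ge-9\eta$ on heavy cubes.

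Suppose that a heavy cube contains a point with $k_1-k_2=\zeta+2\eta$, $\zeta>0$. Its image under $k_1\leftrightarrow k_2$ is also heavy. By Lemma 1(b), with probability at least $1-2e^{-1/\eta}$ there are $\sigma',\sigma''$ of cost at most $\eta^{-5}$ whose overlaps with $\sigma_0$ lie in these two cubes. Thus
$$k_1(\sigma_0\sigma')-k_1(\sigma_0\sigma'')\ge\zeta,\qquad k_2(\sigma_0\sigma'')-k_2(\sigma_0\sigma')\ge\zeta. \tag{8}$$

Let $k$ be $k_1$, $k_2$ or $(k_1+k_2)/2$. Label the three configurations $\sigma^1,\sigma^2,\sigma^3$ so that $k(\sigma^2\sigma^3)$ is the largest overlap. Choose $z\in\eta\mathbb Z$ exceeding it by an amount in $[\eta,2\eta)$; then $\nu(k\le z)\ge\eta^4$.

Apply Lemma 2 to duplicate $\sigma^2$ relative to $\sigma^1,\sigma^3$. Apply it again, with threshold $z+5\eta$, to duplicate $\sigma^3$ relative to $\sigma^1$ and the $r$ copies of $\sigma^2$. Only $O(1/\eta)$ instances of the lemma can occur, so all hold together with probability at least $1/2$.

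The barycenters $m_2,m_3$ of the two groups of unit vectors satisfy $|m_i|^2\le z+13\eta$ and $m_2\cdot m_3\ge z-12\eta$. So $|m_2-m_3|^2\le50\eta$. Taking the product with the vector of $\sigma^1$, we find that the two smallest overlaps of the triangle differ by at most $\eta'=10\eta+\sqrt{50\eta}$.

If $\zeta>4\eta'$, this fact and (8) give
$$k_1(\sigma'\sigma'')\le k_1(\sigma_0\sigma'')+\eta',\qquad k_2(\sigma'\sigma'')\le k_2(\sigma_0\sigma')+\eta'.$$
For $k=(k_1+k_2)/2$, the overlap $k(\sigma'\sigma'')$ then lies below both others by at least $\zeta/2-\eta'>\eta'$, a contradiction.

Hence $(a-b)^2\le|k_1-k_2|+4(k_3)_-\le C\sqrt\eta$ on heavy cubes. Everywhere $|a-b|\le1-ab\le3D$, and the other cubes have total mass at most $C\eta$. So $\nu((a-b)^2)\le C\eta^{1/4}$.

Put $k_0=(a^2+b^2)/2$ and $\phi=(a-b)^2/2$, so that $D=1-k_0+\phi/3$. We drop the normalization $\nu(D)=1$. When $\nu(D)\ge V^{-1/4}$ we rescale and take $\eta$ to be a small negative power of $\log V$. Otherwise we use $\phi\le3D$. In both cases, for large $V$,
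$$\Sigma\succeq V\xi(\bar k)\quad\Longrightarrow\quad\nu(\phi)\le\omega(V)\big(1+\nu(1-k_0)\big). \tag{9}$$

Finally assume only $\Sigma\succeq Vab$. Let $\omega=\omega(\sqrt V)$ be the constant in (9), and put
$$K=(1+\omega)k_0-ab,\qquad\text{so that}\qquad K(\mathbf 1)-K=\omega(1-k_0)-\phi .$$
Along the path $\Sigma+\sqrt V\xi(\bar k)+tVK$, $0\le t<1$, (9) shows that the derivative of $\mathcal E$ is at least $-V\omega/2$. Using $\xi(\bar k)\ge\bar k$, and then concavity at $\Sigma$,
$$\mathcal E(\Sigma)-\tfrac12V\omega\ \le\ \mathcal E(\Sigma+\sqrt V\,\bar k+VK)\ \le\ \mathcal E(\Sigma)+\tfrac12\sqrt V\,\nu(D)+\tfrac12V\big[\omega\,\nu(1-k_0)-\nu(\phi)\big].$$
Here $\nu$ is the measure of $\Sigma$ itself. Solving for $\nu(\phi)$ and using $\nu(1-k_0)=\nu(1-a^2)$ proves (b). ∎

We return to the lattice. Let $\Sigma_s=\Sigma_0+s^2\xi(q)$ for $0<s\le\sqrt N$. This kernel is regular, and we call its measure $\nu_s$. The extra term is only a device and will be removed. Until $R$ is fixed, constants depend only on $\alpha$ and $\delta$. As in Dyson's argument for long range ferromagnets [19], we lose a summable amount at each scale.

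Fix $\gamma>1$ with $\alpha\gamma<6$, and put $\ell_j=R^{\gamma^j}$. Let $f_0(x)$ be the average of $\tau$ over the ball of radius $\ell_0$ around $x$. Let $f_{j+1}(x)$ be the average of $f_j$ over the ball of radius $\ell_{j+1}$ around $x$. Stop at the first ball that covers the torus. Define
$$Q_j=N^{-1}\sum_xf_j(x)^2,$$
so that the last $Q_j$ equals $q^2$. Each $Q_j-Q_{j+1}$ is an average of terms $\frac12(f_j(x)-f_j(y))^2$ with $|x-y|\le2\ell_{j+1}$.

Comparing coefficients gives $\Sigma_0\succeq\delta_0NQ_0$, with $\delta_0=3^{-\alpha}\delta/2$. Since $\mathcal E(\Sigma_s)\le CN$, the sum rule (2) yields
$$\nu_s(u)\le C,\qquad\nu_s(1-Q_0)\le C. \tag{10}$$

For large $R$ and before the last step, $f_j(x)$ is a normalized kernel with coefficients at most $\ell_j^{-3}$, supported within distance $2\ell_j$ of $x$. For $|x-y|\le2\ell_{j+1}$ it follows that
$$\Sigma_0\succeq V_j\,f_j(x)f_j(y),\qquad V_j=\tfrac12\,5^{-\alpha}\delta\,\ell_j^{\,6-\alpha\gamma}.$$
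The reflection $x'\mapsto x+y-x'$ preserves $\Sigma_s$ and exchanges $f_j(x)$ with $f_j(y)$. By Lemma 3(b) and translation invariance,
$$1+\nu_s(1-Q_{j+1})\le\big(1+\omega(V_j)\big)\big(1+\nu_s(1-Q_j)\big).$$
The errors $\omega(V_j)\le C(\gamma^j\log R)^{-c}$ are summable. Thus, uniformly in $L$ and $s$,
$$\nu_s(1-q^2)\le C,\qquad\nu_s(Q_j-q^2)\le C(\gamma^j\log R)^{-c}. \tag{11}$$
Also $1-q\le2(1-q^2)+2\cdot\mathbf 1_{q\le-1/2}$, so Lemma 3(a) with $\theta=1/4$ gives
$$\nu_s(1-q)\le C(1+1/s). \tag{12}$$

So far all excitations could still be microscopic. To exclude this we show that replacing part of the tail by a random field gains an extensive energy:
$$\mathcal E\big(\Sigma_0+\delta_0N(2q-Q_0)\big)\ge\mathcal E(\Sigma_0)+cN, \tag{13}$$
with $c>0$ *independent of $R$*. We use Guerra's one step bound [20], in its finite range form [11], to improve on the replica symmetric value, as Toninelli did in mean field [21].

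Let $X^b$ be the pair field with kernel $\Sigma_0-\delta_0NQ_0$, without constant term. Let $F(b)=\max_\sigma[X^b(\sigma)+\sum_xb_x\sigma_x]$. For $0\le\lambda\le\frac12$ and $p=1-\lambda$, define
$$\Psi(b)=\log\mathbb E_z\exp F\big(b+\sqrt{2\delta_0\lambda}\,z\big),\qquad\Phi(\lambda)=\mathbb E\,\Psi(b).$$
Here the $z_x$ are independent standard Gaussians, and the $b_x$ are independent centered Gaussians of variance $2\delta_0p$. The left side of (13) is $\Phi(0)$. We claim that
$$\mathcal E(\Sigma_0)\le\Phi(\lambda)-\tfrac12\delta_0N(1-p^2). \tag{14}$$

To see this, multiply both random fields by $\sqrt{1-t}$, and add to $X^b$ an independent field with kernel $t\delta_0NQ_0$. Replace the maximum by $\beta^{-1}\log\sum e^{\beta(\cdot)}$, with $\beta>1$. Integration by parts gives the $t$-derivative
$$-\tfrac12\delta_0N\Big[1-p^2+(\beta-1)\,\mathbb E\langle Q_0-2q+1\rangle_{\rm same}+\mathbb E\langle Q_0-2pq+p^2\rangle_{\rm ind}\Big].$$
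In the first average the two replicas share $z$, and in the second they use independent copies. In both, $z$ is tilted by $e^F$. Both averages are nonnegative because $Q_0\ge q^2$. Integrating in $t$ and letting $\beta\to\infty$ proves (14).

Put $m_x=\partial\Psi/\partial b_x$. Since $\partial_\lambda\Psi=\delta_0\sum_x(\partial^2\Psi/\partial b_x^2+m_x^2)$, we have $\Phi'=\delta_0N\,\mathbb Em_x^2$. The right side of (14) therefore has $\lambda$-derivative
$$\delta_0N\big[\lambda-\mathbb E(1-m_x^2)\big]. \tag{15}$$

Write $\tilde{\mathbb E}$ for the tilted average over $z$. As $F$ is 1-Lipschitz in $z_x$, we have $\tilde{\mathbb E}|z_x|\le C$. Convexity of $\Psi$ and one integration by parts then give
$$0\le\partial m_x/\partial b_x\le C/\sqrt\lambda .$$

We also need to locate the zero of $m_x$. Let $e_x\ge0$ be the cost of reversing only spin $x$ in the maximizer of $F$. The sum $\sum_xe_x$ is four times the pair term plus twice the field term, so $\mathbb E\tilde{\mathbb E}e_x\le C$. Changing $b_x$ by $\pm M$ increases $F$ by at least $M-e_x$. By Jensen's inequality it increases $\Psi$ by at least $M-\tilde{\mathbb E}e_x$.

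So the convex function $b_x\mapsto\Psi$ has a minimizer within $1+\tilde{\mathbb E}e_x$ of $b_x$. Let $b^*$ be the minimizer of least modulus. It is independent of $b_x$, and $\mathbb E|b^*|\le C$.

With probability at least $1/2$, $b^*$ lies in a fixed bounded interval, where the density of $b_x$ is bounded below. Also $|m_x|\le1/2$ when $|b_x-b^*|\le c\sqrt\lambda$. Hence $\mathbb E(1-m_x^2)\ge c\sqrt\lambda$. So (15) is at most $-\delta_0N\lambda$ on a fixed interval $(0,\lambda_0]$, and integrating proves (13).

We can now prove the theorem. Adding $s^2\xi(q)$ changes $\mathcal E$ by at most $s\sqrt{2N}$. For fixed $s$ and large $L$, (13) and Lemma 1(c) therefore give
$$\nu_s(1-2q+Q_0)\ge c_1,$$
where $c_1>0$ depends only on $\alpha$ and $\delta$. Pointwise,
$$1-2q+Q_0\le4(1-Q_0)^2+9(Q_0-q^2)+4\cdot\mathbf 1_{q\le-1/2}.$$
By (11), we can choose $R_0$ so that $\nu_s(Q_0-q^2)\le c_1/100$ for $R\ge R_0$. By (12) and Lemma 3(a), we can choose a fixed large $s$ so that $\nu_s(q\le-\frac12)\le c_1/16$. Then $\nu_s((1-Q_0)^2)\ge c_1/8$.

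Fix $R\ge R_0$; constants may now depend on it. Joining $x$ to $x+y$ by a lattice path shows that
$$1-N^{-1}\sum_x\tau_x\tau_{x+y}\le3|y|\,u,\qquad\text{hence}\qquad1-Q_j\le12\,\ell_j\,u. \tag{16}$$
Thus $\nu_s(u^2)\ge c$. With (10), this gives $\nu_s(u\ge2u_1)\ge c$ for some $u_1>0$. By Lemma 1(b) there is a constant $E$ such that, with probability at least $3/4$, two configurations at distance $u\ge2u_1$ both have cost at most $E$ for $\Sigma_s$.

We transfer them to $H$. Write the field of $\Sigma_s$ as $X_s=-H+sY$. Since $X_0=2X_s-X_{2s}$, both configurations have cost at most $2E+\Xi$ for $H$, where
$$\Xi=\max X_0+\max X_{2s}-2\max X_s\ge0 .$$
By Lemma 1(c) and (12),
$$\mathbb E\,\Xi\le\mathcal E(\Sigma_{2s})-\mathcal E(\Sigma_0)\le\int_0^{2s}s'\,\nu_{s'}(1-q)\,ds'\le C.$$
Markov's inequality and the triangle inequality now give a constant $E_1$ such that, for all large $L$,
$$\mathbb P\big(\text{some }\sigma\text{ has }u(\sigma_0\sigma)\ge u_1\text{ and }H(\sigma)-H(\sigma_0)\le E_1\big)\ge\tfrac12 . \tag{17}$$

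To reach every $\epsilon>0$, we turn (17) into a density at zero cost. Fix $L$ and now take $s$ small. Then the event in (17), with $E_1+1$ in place of $E_1$, has probability at least $1/3$ for $X=X_s$. Choose $0<\mu<\min(1,\alpha-3)$. By (16), the function $W=\Sigma_s(\mathbf 1)-\Sigma_s$ satisfies
$$3Nu\le W\le CNu^\mu+s^2 .$$

Let $X'$ be an independent copy of $X$, and let $\sigma(\varphi)$ maximize $X\cos\varphi+X'\sin\varphi$. For small $\varphi>0$, the event $\sigma(\varphi)=\sigma_0\tau$ requires
$$\Delta(\tau)\le\tan\varphi\,\big(X'(\sigma_0\tau)-X'(\sigma_0)\big).$$
Its probability is thus at most $\varphi\,\rho(\tau)\sqrt{W(\tau)}+o(\varphi)$. Subdivide a finite angle, and use rotation invariance and the triangle inequality. With $u_\varphi=u(\sigma_0\sigma(\varphi))$ and $\tan\varphi=N^{-1/2}$, this gives
$$\mathbb E\,u_\varphi\le\varphi\,\nu_s(u\sqrt W)\le C\,\nu_s(u^{1+\mu/2})+Cs. \tag{18}$$

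For a lower bound consider
$$\Gamma=\max\big(X+N^{-1/2}X'\big)-X(\sigma_0)-N^{-1/2}X'(\sigma_0)\ge0 .$$
Its mean is $(\sqrt{1+1/N}-1)\,\mathcal E(\Sigma_s)\le C$. On an $X$-event of probability at least $1/6$, the excitation above exists and $\mathbb E[\Gamma|X]\le6C$. On that event $\Gamma$ is at least $-E_1-1$ plus a centered Gaussian of variance at least $6u_1$. Hence $\mathrm{Var}(\Gamma|X)\ge c$ there.

The Gaussian Poincaré inequality gives
$$\mathrm{Var}(\Gamma|X)\le2N^{-1}\,\mathbb E\big[W(\sigma_0\sigma(\varphi))\,\big|\,X\big].$$
So $\mathbb Eu_\varphi^\mu\ge c$, and $\mathbb Eu_\varphi\ge c$ by Jensen's inequality. By (18) and (10), there are $u_2,c>0$, independent of $L$, such that $\nu_s(u\ge2u_2)\ge c$ for all sufficiently small $s$.

Apply Lemma 1(b) to $g=\epsilon u_2\mathbf 1_{u\ge2u_2}$, and let $s\to0$ at fixed $L$. With probability at least $1-e^{-c\epsilon u_2}$, $H$ has an excitation with $u\ge2u_2$ and cost at most $\epsilon u_2$. The perturbed GS maximizes $\epsilon u$ minus the cost, so it has $u\ge u_2$. This proves (i).

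For (ii), take $g=T(Q_j-q^2)\ge0$ with $T$ and $j$ fixed. We have $\Sigma_0\succeq c_jNQ_j$ and $\Sigma_0\succeq cL^{6-\alpha}q^2$. Hence $\|g\|\to0$ as $L\to\infty$, uniformly in $s$. Use the lower bound of Lemma 1(b) with (11) and (16), and let $s\to0$. With probability at least $1-CT\gamma^{-cj}-o(1)$, every $\sigma$ satisfies
$$1-q(\sigma_0\sigma)^2\le12\,\ell_j\,u(\sigma_0\sigma)+\frac{H(\sigma)-H(\sigma_0)}{T}.$$
Take $T=2E/\eta$ and then $j$ large. This proves (ii), with $c'=\eta/(24\ell_j)$. ∎

In conclusion, the space filling response that Marinari and Parisi inferred from their data is a theorem for explicit 3D Ising spin glasses with Gaussian pair couplings in zero field. It holds at every perturbation strength, with all parameters fixed as $L\to\infty$. The added variance can be arbitrarily small, and the decay of the couplings can be arbitrarily close to $|x|^{-3}$. Translation invariance and summability of the variances therefore cannot, by themselves, rule out such excitations.

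The result stops short of the nearest neighbor model. Our constants degenerate as $\delta\to0$, and it is the tail that carries the overlap from one scale to the next: the same proof works in any dimension $d$ with $d<\alpha<2d$. We also do not determine the limiting value of $1-q_l$, or show that the excitations reach site overlap zero.

**References**

[1] M. Palassini and A. P. Young, Phys. Rev. Lett. **85**, 3017 (2000).

[2] E. Marinari and G. Parisi, Phys. Rev. Lett. **86**, 3887 (2001), cond-mat/0007493.

[3] M. Mézard, G. Parisi and M. A. Virasoro, *Spin Glass Theory and Beyond* (World Scientific, 1987).

[4] D. S. Fisher and D. A. Huse, Phys. Rev. B **38**, 386 (1988).

[5] F. Krzakala and O. C. Martin, Phys. Rev. Lett. **85**, 3013 (2000).

[6] M. Palassini, F. Liers, M. Jünger and A. P. Young, cond-mat/0212551.

[7] C. Chilin, E. Marinari, V. Martín-Mayor, G. Parisi, J. J. Ruiz-Lorenzo and D. Yllanes, arXiv:2606.07197.

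[8] S. Franz and G. Parisi, cond-mat/0006188.

[9] S. Chatterjee, arXiv:2301.04112.

[10] C. M. Newman and D. L. Stein, arXiv:2510.27507.

[11] S. Franz and F. L. Toninelli, Phys. Rev. Lett. **92**, 030602 (2004); J. Phys. A **37**, 7433 (2004).

[12] P. M. Aronow, P. Lopatto, E. Marinari and G. Parisi, arXiv:2612.47098.

[13] G. Kotliar, P. W. Anderson and D. L. Stein, Phys. Rev. B **27**, 602 (1983).

[14] A. Prékopa, Acta Sci. Math. (Szeged) **34**, 335 (1973).

[15] H. J. Brascamp and E. H. Lieb, J. Funct. Anal. **22**, 366 (1976).

[16] D. Panchenko, Ann. of Math. **177**, 383 (2013).

[17] M. Talagrand, *Mean Field Models for Spin Glasses*, Vol. II (Springer, 2011).

[18] D. Panchenko, Ann. Probab. **43**, 3494 (2015).

[19] F. J. Dyson, Commun. Math. Phys. **12**, 91 (1969).

[20] F. Guerra, Commun. Math. Phys. **233**, 1 (2003).

[21] F. L. Toninelli, Europhys. Lett. **60**, 764 (2002).
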